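# The Hassett–Keel program down to α = 22/37 via finite Hilbert points

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge4$ and every rational $\alpha\in[22/37,\,7/10)$, we construct the log canonical model $\overline M_g(\alpha)$ as a GIT quotient of finite Hilbert points of bicanonical curves, and we classify the semistable curves. This gives the steps of the Hassett–Keel program at $19/29$, $12/19$ and $17/28$, and two further steps in odd genus.

## 1. Introduction

We work over $\mathbb C$ and fix $g\ge 4$. The Hassett–Keel program asks for a description of
$$\overline M_g(\alpha)=\operatorname{Proj}\bigoplus_{N\ge0}H^0\big(\overline{\mathcal M}_g,\lfloor N(K+\alpha\delta)\rfloor\big)$$
as the good moduli space of a stack of curves.

### Previous results

Hassett and Hyeon solved this for $\alpha>7/10-\epsilon$ by asymptotic GIT [HH09, HH13]. Alper, Fedorchuk, Smyth and van der Wyck reached $\alpha>2/3-\epsilon$ without GIT [AFSW]. This has remained the best result in arbitrary genus. The program is complete for $g\le4$; see [ADLW].

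The next walls were predicted to be $19/29$, $12/19$ and $17/28$ [AFS16]. Constructing the first of them is Problem 5.7 of [AHL]. Recently, Tasin and Viviani [TV] restricted the singularities of $\Theta$-semistable curves for $\alpha\ge5/9$ and gave a prediction for the next threshold. Gori, Modin and Pernice [GMP2] constructed proper, non-projective moduli spaces of curves with $A_5$-singularities. Neither work constructs a new $\overline M_g(\alpha)$.

Finite Hilbert points of bicanonical curves have long been expected to give the next models [HH13, MS]. The *general* smooth bicanonical curve is known to have semistable $m$-th Hilbert point for $m\ge2$, and stable for $m\ge3$ [AFS13]. Fedorchuk and Grimes [FG] obtained the wall at $2/3$ for $\overline M_{2,1}$ from second Hilbert points.

### New results

Let $\mathcal A$ be the stack of connected reduced projective curves of genus $g$ with $\omega$ ample and only singularities $A_j:y^2=x^{j+1}$. It is smooth and irreducible, and the complement of $\overline{\mathcal M}_g$ has codimension at least two. For rational $u\in(0,3/4]$ put
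$$\ell_u=(10-u)\lambda-\delta,\qquad \alpha(u)=\frac{7-2u}{10-u}\in\Big[\frac{22}{37},\frac7{10}\Big).$$
Then $K+\alpha(u)\delta$ is a positive multiple of $\ell_u$.

Put $n=3g-3$, $d=4g-4$, $N_k=n+(k-1)d$ and $V=\mathbb C^n$. Let $\mathrm{Gr}_k$ be the Grassmannian of $N_k$-dimensional quotients of $\operatorname{Sym}^kV$. Mumford's relation $\lambda_j:=\det\pi_*\omega^j=\lambda+\binom j2(12\lambda-\delta)$ extends to $\mathcal A$. So on bicanonical curves the $\mathrm{SL}(V)$-linearized Plücker bundle of $\mathrm{Gr}_k$ corresponds to
$$\lambda_{2k}-\frac{kN_k}{n}\lambda_2=\frac{2k(k-1)}3\,\ell_{3/(2k)}.$$

Let $m=\lfloor 3/(2u)\rfloor\ge2$. There are unique rationals $a>0$, $b\ge0$ such that $\mathcal O(a,b)$ on $\mathrm{Gr}_m\times\mathrm{Gr}_{m+1}$ corresponds to $\ell_u$. Let $H_u$ be the closure in this product of the locus of smooth bicanonical curves, with this linearization. If $u=3/(2m)$, then $b=0$ and we omit the second factor.

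**Theorem A.** *Every semistable point of $H_u$ is the Hilbert point of a bicanonically embedded curve in $\mathcal A$. The stack $\mathcal S(u)=[H_u^{ss}/\mathrm{PGL}(V)]$ is an open substack of $\mathcal A$, and its projective good moduli space is*
$$H_u/\!\!/\mathrm{SL}(V)\cong\overline M_g(\alpha(u)).$$

To describe $\mathcal S(u)$, let $C\in\mathcal A$ and $2\le j\le5$. A *branch* of $C$ is a point of its normalization.

- A *joint* of type $j$ is an $A_j$-point of $C$. Its *ends* are its one or two branches.
- A *piece* of type $j$ is an open subset of $C$ isomorphic to an affine curve $y^2=f(x)$ with $\deg f=j+1$, repeated roots allowed. Its *ends* are its one or two branches at infinity.
- A *chain* is a nonempty linear or cyclic sequence of pairwise disjoint joints and pieces, alternating in kind, each attached to the next by a common end. (A cycle of length two uses two common ends.) The remaining ends are *loose*. A loose end of a piece must lie at a node of $C$ or, for type 5 only, at a smooth point.
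- A branch of a singular point is *dangling* if it lies on a rational component carrying no other branch of a singular point.

Put $c_2=c_3=2+u$, $c_4=4u$, $c_5=3u$. The *weight* of a chain $K$ is
$$w_u(K)=\sum_{\text{pieces}}c_j-\sum_{\text{joints}}c_j+\#\{\text{non-dangling loose ends of joints}\}-\#\{\text{loose ends of pieces at nodes}\}.$$

**Theorem B.** *A curve $C\in\mathcal A$ lies in $\mathcal S(u)$ if and only if it has at worst $A_5$-singularities and $w_u(K)\le0$ for all its chains. It is stable if and only if, in addition, all these inequalities are strict.*

A smooth curve has no chains. Hence **every smooth bicanonical curve of genus $g\ge4$ has stable $m$-th Hilbert point for every $m\ge2$.**

**Theorem C.** *The stack $\mathcal S(u)$ can change only at the values below. For $g\ge6$ all of them are walls, except that the starred ones occur exactly when $g$ is odd.*

| $u$ | $\alpha$ | A curve that becomes unstable as $\alpha$ decreases |
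|---|---|---|
| $1/4$ | $2/3$ | genus 2 tail attached at a Weierstrass point |
| $2/7^*$ | $45/68$ | tacnodal chain of curves of genera $2,1,\dots,1,2$, the genus 2 curves attached at Weierstrass points |
| $1/3$ | $19/29$ | general genus 2 tail |
| $2/5^*$ | $31/48$ | tacnodal chain of curves of genera $2,1,\dots,1,2$, attached at general points |
| $1/2$ | $12/19$ | general genus 2 tail attached at a tacnode |
| $2/3$ | $17/28$ | genus 2 bridge attached at conjugate points |

*At each wall, the inclusions $\mathcal S(u\pm\epsilon)\subset\mathcal S(u)$ induce projective birational morphisms of log canonical models. The divisor $\Delta_2$ is contracted at $19/29$.*

The starred walls are absent from the predictions of [AFS16, Table 3]. We prove nothing for $\alpha<22/37$, the value corresponding to the second Hilbert point.

### Method and quoted results

We follow the idea of [FG]. One varies the linearization on low-degree Hilbert points, shows first that all semistable points are bicanonical curves, and then propagates semistability using curves with $\mathbb G_m$-action. In [FG] the first step uses the cubic scrolls containing the curves. We replace these by a Castelnuovo-type estimate for reducible, non-reduced curves. This gives a version of Gieseker's potential stability theorem [Gi] in every degree $m\ge2$.

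Besides standard GIT and deformation theory, we use four results. A *subcurve* is a nonempty Cohen–Macaulay closed subscheme of pure dimension one.

**(Q1)** [CFHR, Theorem 1.1]. Let $L$ be a line bundle and $\xi$ a finite subscheme on a projective Cohen–Macaulay curve. If $\deg L|_Y>-2\chi(\mathcal O_Y)+\deg(\xi\cap Y)$ for every subcurve $Y$, then $H^0(L)\to H^0(L|_\xi)$ is onto.

**(Q2)** Green's linear syzygy theorem [E, Theorem 7.1]. Let $M=\bigoplus_{i\ge0}M_i$ be a finitely generated $\operatorname{Sym}V$-module with $M_0\neq0$. The linear strand of its minimal resolution has length at most $\max(\dim M_0-1,\dim\mathcal R)$, where $\mathcal R=\{v\otimes\eta\in V\otimes M_0:v\eta=0\}$.

**(Q3)** [AFS13]. A general smooth bicanonical curve has semistable $k$-th Hilbert point for each $k\ge2$.

**(Q4)** [HH13, Theorem 2.14]. Suppose $C\in\mathcal A$ has at worst tacnodes, no connected genus one subcurve meeting the rest in a single point, and no elliptic chain (a tacnodal chain of genus one curves with both ends at nodes). Then its $k$-th bicanonical Hilbert point is semistable for $k\gg0$.

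## 2. Semistable limits are bicanonical curves

Let $\mathcal X\subset\mathbb P^{n-1}_{\mathbb C[[t]]}$ be flat, with generic fibre a smooth bicanonical curve. Let $R=\operatorname{Sym}V/I$ be the reduction modulo $t$ of its homogeneous coordinate ring. Then $\dim R_k=N_k$ for $k\ge1$. The scheme $X=\operatorname{Proj}R$ is connected, of degree $d$ and arithmetic genus $g$. Put $L=\mathcal O_X(1)$.

Let $\rho$ be a basis of $V$ with nonnegative integer weights of sum $|\rho|$. Let $E_k(\rho)$ be the least total weight of a monomial basis of $R_k$. Equivalently, $E_k(\rho)=\sum_{i\ge0}\dim R_k/F_i$, where $F_i$ is spanned by the monomials of weight at most $i$. Put
$$D_k(\rho)=E_k(\rho)-\frac{k(4k-1)}3|\rho|.$$
By the Hilbert–Mumford criterion, $R$ gives a semistable point of $H_u$ exactly when $aD_m(\rho)+bD_{m+1}(\rho)\le0$ for all $\rho$. This implies:

$(*)$ No $\rho$ has both $D_m(\rho)>0$ and $D_{m+1}(\rho)>0$.

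**Theorem 2.1.** *If $(*)$ holds for some $m\ge2$, then $X\in\mathcal A$, $R=\bigoplus_kH^0(\omega_X^{2k})$, and $I$ is generated by quadrics.*

Throughout the proof, $k\ge2$. For a subspace $W\subset V$, use weight 0 on $W$ and weight 1 on a complement. With $\mathfrak a=WR$,
$$E_k(W)=\sum_{j=1}^k\dim(R/\mathfrak a^j)_k=k\dim(R/\mathfrak a)_k+\tau_k,\qquad \tau_k=\sum_{i=1}^{k-1}(k-i)\dim(\mathfrak a^i/\mathfrak a^{i+1})_k.\tag{1}$$

Let $J\subset\mathcal O_X$ be the ideal sheaf of $\mathfrak a$, and suppose $J\ne\mathcal O_X$. Then
$$\tau_k\ge1\ \text{ if }J\neq0,\qquad \tau_k\ge\tbinom k2\ \text{ if }\dim\operatorname{supp}J=1.\tag{2}$$
Indeed, if $J^i\ne0$, then $J^i\ne J^{i+1}$ by Nakayama's lemma and connectedness. So $\mathfrak a^i/\mathfrak a^{i+1}$, being generated in degree $i$, is nonzero in all degrees $\ge i$. This proves (2) unless $J$ is nilpotent with one-dimensional support. In that case some generator of $\mathfrak a/\mathfrak a^2$ is supported on a curve, so $\dim(\mathfrak a/\mathfrak a^2)_k\ge k$, which suffices.

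For a subscheme $Y\subset\mathbb P^{n-1}$, write $h_Y$ for its Hilbert function, $r_Y=h_Y(1)$, and $W_Y\subset V$ for the linear forms vanishing on it. For a subcurve, write $e_Y$ for its degree and $\chi_Y=\chi(\mathcal O_Y)$. Let $Z$ be the largest subcurve of $X$.

### Step 1. $Z$ is locally planar

Suppose $p\in Z$ has embedding dimension at least 3. Its multiplicity is then at least 3, and Macaulay's bound gives $\dim\mathfrak m_p^i/\mathfrak m_p^{i+1}\ge3$ for all $i\ge1$. By (1), $E_k(W_p)\ge\sum_{j=1}^k(3j-2)$. Thus $D_k(W_p)\ge k(k-1)/6>0$, contrary to $(*)$.

Consequently subcurves of $Z$ are determined by their cycles, and we write them additively.

### Step 2. A Castelnuovo lemma

Take a general $x\in V$ and put $\Gamma_Y=Y\cap\{x=0\}$. The scheme $\Gamma_Z$ is curvilinear, so a subscheme $\Delta\subset\Gamma_Z$ is determined by its length at each point. Put $\theta(\Delta)=\deg\Delta-2r_\Delta$. Then
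$$\theta(\Delta\cup\Delta')+\theta(\Delta\cap\Delta')\ge\theta(\Delta)+\theta(\Delta').\tag{3}$$
Call $\Delta$ *crowded* if it is nonempty and $\theta(\Delta)\ge0$. A crowded scheme has $r_\Delta\ge2$.

*If $\Delta$ has no crowded subscheme, it imposes independent conditions on quadrics.* Otherwise, after trivializing $L|_\Delta$, some nonzero functional $\varphi$ on $\mathcal O_\Delta$ kills all quadrics. The radical of the form $\varphi(vv')$ is an ideal. On the quotient the form is nondegenerate and the image of $V$ is isotropic, so this ideal defines a crowded subscheme.

As $x$ varies, monodromy acts on the subschemes of $\Gamma_Z$ and preserves $\theta$. The monodromy group is the product, over the integral components $B$, of the full symmetric groups of $\Gamma_B$. Indeed, it surjects onto each factor by Harris's uniform position theorem. Distinct nonlinear components have distinct dual hypersurfaces, so it contains a transposition of each nontrivial factor acting trivially on the others.

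**Lemma 2.2.** *If $\Gamma_Z$ has a crowded subscheme, some subcurve $Y$ satisfies one of:*

1. $h_{\Gamma_Y}(2)>\frac43r_Y$;
2. $r_Y=3$ *and* $e_Y\ge4$;
3. $r_Y=4$, $e_Y\ge6$ *and* $h_{\Gamma_Y}(2)\ge5$.

*Proof.* Choose $Y$ minimal such that $\Gamma=\Gamma_Y$ has a crowded subscheme. Write $e=e_Y$, $r=r_Y$ and $\gamma=r_\Gamma$. By (3), there is a largest subscheme of $\Gamma$ maximizing $\theta$. It is crowded and monodromy invariant, so by minimality it equals $\Gamma$. In particular $e\ge2\gamma$.

*We first show $r=\gamma+1$.* Filter $V/W_Y\subset H^0(Y,L)$ by the subspaces $V^j$ of sections divisible by $x^j$. The map $v\mapsto(v/x^j)|_\Gamma$ identifies $V^j/V^{j+1}$ with a subspace $U_j\subset H^0(\Gamma,L^{1-j})$. We have $\dim U_0=\gamma$ and $\sum\dim U_j=r$.

The $V^j$ form vector bundles as $x$ varies in a dense open set. So for any $z\in V$, an element $v=x^jh\in V^j$ deforms to $v+\epsilon v'=(x+\epsilon z)^j(h+\epsilon h')$, where $\epsilon^2=0$. Then $v'=x^{j-1}(jzh+xh')$. Hence $U_0U_j\subset U_{j-1}$ for $j\ge1$.

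Let $xh\in V^1$. Subtracting a constant, assume that $h\in H^0(\mathcal O_Y)$ vanishes on an integral component $B$. Suppose $h|_\Gamma\ne0$, and let $\Delta',\Delta''\subset\Gamma$ be defined by $(h)$ and $\operatorname{ann}(h)$. Their degrees add up to $e$. The subspace $hU_0\subset U_0$ has dimension $r_{\Delta''}$ and vanishes on $\Delta'$. Therefore $\theta(\Gamma)\le\theta(\Delta')+\theta(\Delta'')$, so $\Delta''$ is crowded. But $\operatorname{ann}(h)$ is nonzero at each point of $\Gamma_B$, so $\Delta''\subset\Gamma_{Y-B}$. This contradicts minimality.

Thus $U_1=\mathbb C$. Since $U_0$ contains a unit and has dimension at least 2, the inclusions $U_0U_j\subset U_{j-1}$ force $U_j=0$ for $j\ge2$. So $r=\gamma+1$.

*Next we bound $h_\Gamma(2)$.* Let $B$ be an integral component, of multiplicity $s$ in $Y$, with $\Gamma_B=\{p_1,\dots,p_l\}$. Let $\Delta_j$ be obtained from $\Gamma_{Y-B}$ by raising the length to $s$ at $p_1,\dots,p_j$. Take $j$ least such that $\Delta_j$ contains a crowded $\Sigma$. Then
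$$h_\Gamma(2)\ge\deg\Delta_{j-1}=e-(l-j)-1.$$

Suppose $\Sigma$ is supported at two or more points. For $j\le i\le l$, let $\Sigma_i$ be its image under the transposition of $p_j$ and $p_i$. For $i>j$, the scheme $(\Sigma_j\cup\dots\cup\Sigma_{i-1})\cap\Sigma_i$ is nonempty and lies in $\Delta_{j-1}$, so it has $\theta\le-1$. By (3),
$$e-2\gamma=\theta(\Gamma)\ge\theta(\Sigma_j\cup\dots\cup\Sigma_l)\ge l-j.$$
The bound $e-2\gamma\ge l-j$ also holds if $l=1$. In both cases $h_\Gamma(2)\ge2r-3$ and $e\ge2r-2$, which gives one of the three alternatives.

It remains to treat $\Sigma$ supported at one point, with $l\ge2$. Then $\deg\Sigma=s$ and $Y=sB$. If $r_\Sigma\ge3$, then $s\ge6$ and $e\ge12$, so
$$h_\Gamma(2)\ge\tfrac56e>\tfrac43(\tfrac e2+1)\ge\tfrac43r.$$

If $r_\Sigma=2$, then $\Sigma$ is collinear of length at least 4. Take a smooth surface germ containing $Z$ near a general point of $B$. Its general hyperplane section has a flex on $B$, so its second fundamental form vanishes along $B$. Hence the tangent plane of $Z$ is constant along $B$. This plane contains $\Gamma$, so $\gamma=2$ and alternative 2 holds. ∎

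Since $x$ is a nonzerodivisor on each subcurve, $h_Y(k)\ge r_Y+\sum_{j=2}^kh_{\Gamma_Y}(j)$. By (1),
$$D_k(W_Y)\ge k(k-1)\big(h_{\Gamma_Y}(2)-\tfrac43r_Y\big)+\tau_k.\tag{4}$$
So $(*)$ excludes alternative 1.

### Step 3. The two small cases

*$X$ lies in no plane and no smooth quadric surface.* Otherwise the integral surface $\mathcal X$ has embedding dimension at most 3 along $X$, so it is locally a hypersurface. Then $X$ is Cohen–Macaulay, hence a divisor on the plane or quadric. But a plane curve of degree $4g-4$ has genus greater than $g$, and a divisor of genus $g$ on a smooth quadric has degree at most $g+3$.

*Alternative 2.* Suppose the largest subcurve $Y$ in some plane $\Pi$ has degree $e\ge4$. Take $W=W_\Pi$. Then $J\ne0$, and $J$ has one-dimensional support if $e=4$.

For $k\ge4$, we have $h_Y(k)\ge4k-1$ if $e\ge5$, and $h_Y(k)=4k-2$ if $e=4$. In both cases (1) and (2) give $D_k(W)>0$. This settles $m\ge4$.

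For $m\le3$, choose $q\in\Pi$ with $J_q\ne0$, and with $J_q$ of infinite length if $e=4$. This is possible because $X$ is connected. Let $(\mathcal O,\mathfrak m)$ be the local ring of $\mathbb P^{n-1}$ at $q$, and let $\mathfrak w=W\mathcal O$. After dehomogenizing,
$$E_k(W_q)=\sum_{j=1}^k\dim\mathcal O/(I_k+\mathfrak m^j).$$
Put $I_k'=I_k\cap\mathfrak w$. Since $\mathfrak w\cap\mathfrak m^j=\mathfrak m^{j-1}\mathfrak w$,
$$\dim\mathcal O/(I_k'+\mathfrak m^j)\ge\tbinom{j+1}2+\dim J_q/\mathfrak m^{j-1}J_q.$$
If $k<e$, then $I_k'=I_k$, giving $E_k(W_q)\ge5,12,23$ for $k=2,3,4$. If $k=e=4$, then $I_4'$ has codimension at most one in $I_4$, giving $E_4(W_q)\ge20+6-4=22$. These exceed the thresholds $14/3,\ 11,\ 20$, contrary to $(*)$.

*Alternative 3.* Here $h_{\Gamma_Y}(3)\ge6$, so $h_Y(k)\ge6k-3$ and
$$D_k(W_Y)\ge k(2k-5)/3+\tau_k.$$
This contradicts $(*)$ unless $m=2$, $J=0$ and $\dim(R/\mathfrak a)_2=9$. In that case $X$ lies on a quadric surface $Q\subset\mathbb P^3$, which is singular by the above.

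If $Q$ had rank at most 2, then $Z$ would have a plane subcurve of degree at least $d/2$, which we have excluded. So $Q$ is a cone, with vertex $q$. As $d>6$, all forms in $I_2$ and $I_3$ vanish on $Q$. Then $E_2(W_q)\ge1+4$ and $E_3(W_q)\ge1+4+9$, contrary to $(*)$.

Hence $\Gamma_Z$ imposes independent conditions on quadrics.

### Step 4. $X=Z$ and $L\cong\omega_X^2$

By (4), every subcurve satisfies $e_Y\le\frac43r_Y$. For $Y=Z$ this gives $r_Z=n$, hence $h_Z(k)\ge N_k$. So $R$ is the coordinate ring of $Z$, and $X=Z$. Using also (2),
$$e_Y<\tfrac43r_Y\quad\text{for every proper subcurve }Y.\tag{5}$$

Restriction to $\Gamma_X$ shows that $H^1(L^i)\to H^1(L^{i+1})$ is injective for $i\ge1$. So these groups vanish, as do their analogues on subcurves, and $R_i=H^0(L^i)$. In particular $r_Y\le e_Y+\chi_Y$. By (5),
$$\phi_Y:=e_Y+4\chi_Y>0\quad\text{for every proper subcurve }Y.$$

Write $X=Y+A$. Since $X$ is locally planar, the ideal $\mathcal I_Y$ is a line bundle on $A$. Put $\nu_Y=-\deg\mathcal I_Y$, $\nu_X=0$, and $\kappa_Y=\deg\omega_X|_Y$. By adjunction,
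$$\chi_X=\chi_Y+\chi_A-\nu_Y,\qquad\kappa_Y=\nu_Y-2\chi_Y,\qquad\phi_Y+\phi_A=4\nu_Y.$$
Thus $\nu_Y\ge1$ for proper $Y$, and $\nu_Y\ge2$ if $Y\cong\mathbb P^1$. Hence $\kappa_Y\ge0$ for integral $Y$, and so for all $Y$. The integer $\kappa_Y+\nu_Y$ is even and positive. By (Q1), $\omega_X^2$ is globally generated.

The bundle $T=L\otimes\omega_X^{-2}$ has degree zero, and it has a nonzero section $\sigma$ by semicontinuity. If $\sigma$ vanishes on no subcurve, then $T$ is trivial. Otherwise let $Y\ne X$ be the largest subcurve on which $\sigma$ vanishes, and put $A=X-Y$ and $\nu=\nu_Y$. Then $\sigma$ generically generates $T\otimes\mathcal I_Y$ on $A$, so $\deg T|_A\ge\nu$. Since $\deg T|_Y=\phi_Y-2\nu$, we get $\phi_Y\le\nu$.

The line bundle $M=L\otimes\mathcal I_Y=\omega_X^2\otimes T\otimes\mathcal I_Y$ on $A$ also has a generically generating section. Put $\varepsilon=h^1(A,M)$. Then $W_Y=H^0(A,M)$ and $r_Y=e_Y+\chi_Y-\varepsilon$. Multiplying by that section shows that $h^1(A,M^jL^{k-j})$ is zero for $j<k$ and at most $\varepsilon$ for $j=k$.

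For $\mathfrak a=W_YR$, the space $(\mathfrak a^j)_k$ lies in the image of $H^0(A,M^jL^{k-j})$. Riemann–Roch and (1) give
$$E_k(W_Y)\ge k(ke_Y+\chi_Y)+\tbinom k2\nu-\varepsilon.$$
Therefore $D_k(W_Y)\ge\binom k2\big(\nu-\frac23\phi_Y\big)>0$, a contradiction. So $L\cong\omega_X^2$.

### Step 5. Singularities

Every subcurve satisfies
$$\kappa_Y+\nu_Y\ge4.\tag{6}$$
Otherwise $\kappa_Y=\nu_Y=1$, and $Y$ is an integral curve of degree 2 with $\chi_Y=0$, which is impossible.

Fix $p\in X$ and let $\mu_Y$ be the multiplicity of $Y$ at $p$. We claim $\kappa_Y\ge\mu_Y$. Both sides are additive, so assume $Y$ is integral. For $\mu_Y\le1$, use ampleness. For $\mu_Y=2$, use $2\kappa_Y=e_Y\ge3$. For $\mu_Y\ge3$, use $\kappa_Y\ge2p_a(Y)-2\ge\mu_Y(\mu_Y-1)-2$.

Let $\xi$ be defined by $\mathfrak m_p^{2k}$. By (6) and the claim,
$$\deg(\xi\cap Y)\le3+(2k-2)\mu_Y<(2k-1)\kappa_Y+\nu_Y=\deg L^k|_Y+2\chi_Y.$$
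By (Q1), $R_k\to\mathcal O_{X,p}/\mathfrak m_p^{2k}$ is onto.

Suppose $\mu_X\ge3$. Take a basis of $V$ with orders $0,1,1,\ge2,\dots,\ge2$ at $p$, and give it weights $2,1,1,0,\dots,0$. A monomial of degree $k$ and weight at most $i$ has order at least $2k-i$. Hence
$$E_k\ge\sum_{j=1}^{2k}\dim\mathcal O_{X,p}/\mathfrak m_p^j\ge1+3k(2k-1).$$
So $D_k\ge(k-1)(2k-3)/3>0$, a contradiction. Thus all points of $X$ have multiplicity at most two.

If $X$ is non-reduced, connectedness now forces $X=2B$ with $B$ integral of degree $e=2g-2\ge6$. Then $r_B\le e+1\le\frac76e$ and $(W_BR)^2=0$. So $E_k(W_B)\ge r_B+(k-1)e+(k-1)N_k$, and
$$D_k(W_B)\ge(k-1)\Big(\frac{4k+1}2e-\frac{4k+3}3r_B\Big)\ge\frac29(k-1)(2k-3)e>0.$$
Hence $X$ is reduced, and $X\in\mathcal A$.

### Step 6. Quadrics

The ring $R$ is Cohen–Macaulay with $h$-vector $(1,n-2,g)$, so $I$ is generated in degrees at most 3. By duality, a minimal cubic generator would give the canonical module $\bigoplus_{i\ge0}H^0(\omega_X\otimes L^i)$ a linear strand of length at least $n-3$. Since $g-1\le n-4$, by (Q2) it suffices to show $\dim\mathcal R\le n-4$.

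Suppose $v\eta=0$ with $v,\eta\ne0$, and let $Y\ne X$ be the support of $\eta$. Then $v\in W_Y$ and $\eta\in H^0(\omega_Y)$. Each connected component $Y_i$ has genus $g_i\ge1$, and $g_i+\nu_{Y_i}\ge3$ by (6). By (5),
$$r_Y>\sum_i\big(3g_i-3+\tfrac32\nu_{Y_i}\big)\ge\sum_i(g_i+2)\ge h^0(\omega_Y)+2.$$
So such tensors form a set of dimension at most $n-r_Y+h^0(\omega_Y)-1\le n-4$. This proves Theorem 2.1. ∎

## 3. Proof of Theorem A

Consider the open substack of $\mathcal A$ on which the bicanonical ring is generated in degree one with quadratic relations. Let $P$ be the $\mathrm{PGL}(V)$-torsor of bicanonical embeddings over it.

The map $\iota:P\to H_u$ is a monomorphism, because these curves are cut out by their equations of degree $m$. By Theorem 2.1, $\iota^{-1}(H_u^{ss})\to H_u^{ss}$ is surjective and proper; the valuative criterion need only be checked on arcs with smooth generic curve. It is therefore a surjective closed immersion into a reduced scheme, hence an isomorphism. So $\mathcal S(u)$ is open in $\mathcal A$. It is nonempty by (Q3) and the numerical criterion.

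Let $N$ be large and divisible. An invariant section of $\mathcal O(Na,Nb)$ on $H_u$ lifts to an invariant polynomial in the Plücker coordinates. As in [CH], evaluate this polynomial on the maps
$$\textstyle\bigwedge^{N_k}\operatorname{Sym}^k\pi_*\omega^2\to\lambda_{2k}.$$
This gives a section of $N\ell_u$ on all of $\mathcal A$. We obtain injections
$$H^0(H_u,\mathcal O(Na,Nb))^{\mathrm{SL}(V)}\hookrightarrow H^0(\mathcal A,N\ell_u)\hookrightarrow H^0(\mathcal S(u),N\ell_u).$$
The last space consists of the sections of the ample bundle on the GIT quotient. So the composite is bijective for $N$ large and divisible, and then both maps are bijective. The middle space equals $H^0(\overline{\mathcal M}_g,N\ell_u)$ by the codimension two property. Taking Proj proves Theorem A. ∎

**Corollary 3.1.** *A curve $C\in\mathcal A$ lies in $\mathcal S(u)$ if and only if some section of a positive multiple of $\ell_u$ on $\mathcal A$ is nonzero at $C$.*

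*Proof.* "Only if" is now clear. Conversely, a power of the section comes from an invariant polynomial. So $\operatorname{Sym}^kH^0(\omega_C^2)\to H^0(\omega_C^{2k})$ is onto in the degrees defining $H_u$. As $C$ is smoothable, these quotients give a semistable point of $H_u$, which belongs to some $C'\in\mathcal S(u)$.

By (Q1), $\omega_C^{2m}$ is very ample, so $|\omega_C^2|$ embeds $C$. The image satisfies the degree $m$ equations of $C'$ and has the same Hilbert polynomial. Hence $C=C'$. ∎

## 4. Degenerations and chains

The constructions in this section adapt those of [HH13, AFSW]; see also [GMP1, TV]. The characters are those of [AFS16].

A *degeneration* of $C$ is a $\mathbb G_m$-equivariant family in $\mathcal A$ over $\operatorname{Spec}\mathbb C[t]$, with $\deg t=1$, fibre $C$ at 1, and fibre $C_0$ at 0. Its *weight* $w_u$ is minus the order at $t=0$ of an invariant rational section of $\ell_u$. It is an affine function of $u$. Corollary 3.1 gives
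$$C\in\mathcal S(u)\Rightarrow w_u\le0;\qquad\text{if }w_u=0,\text{ then }C\in\mathcal S(u)\Leftrightarrow C_0\in\mathcal S(u).\tag{7}$$

The *degree* of a branch of a singular point of $C_0$ is the degree of a homogeneous uniformizer. The branches of a non-nodal singular point $p$ share one degree $a_p$.

A component moved by $\mathbb G_m$ is rational, and the two fixed points of its normalization have opposite degrees. By ampleness it passes through a non-nodal singular point. After separating nodes, the moving components therefore form linear or cyclic *rosaries*. Along each rosary the degrees alternate between $s$ and $-s$, for some *speed* $s>0$.

Let $p$ be an $A_j$-point with $j\ge2$, and put $h=\lfloor j/2\rfloor$. Put $\beta_j=h^2$ for even $j$, and $\beta_j=h(h+1)/2$ for odd $j$. The polar differentials $x^i\,dx/y$ at $p$ have total degree $-a_p\beta_j$. The local discriminant has degree $j(j+1)\deg x=a_p\beta_j(8+4/h)$. At a node, the polar differential has degree zero, and the degree of the discriminant is the sum of the two branch degrees. The action on regular differentials of the normalization is trivial. Hence
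$$w_u=\sum_{p\text{ non-nodal}}a_p\,c_{j(p)}+\sum_{\text{branches of nodes}}\text{degree},\qquad c_j=\beta_j\Big(u-2+\frac4h\Big).\tag{8}$$
For $j\le5$ these are the constants of §1.

**Lemma 4.1.** *A chain $K$ in $C$ gives a degeneration of weight $w_u(K)$, in which $K$ is replaced by a rosary with one $A_j$-point for each term of type $j$. The same holds for a single $A_j$-point with any $j\ge2$.*

*Proof.* Normalize $C$ at the joints and at the nodes carrying loose ends. Degenerate each piece to $y^2=x^{j+1}$ by rescaling $x$ and $y$, so that its ends have degree $-1$. On the remaining components take the product family, and blow up the central fibre at each loose end of a joint. If that end is dangling, blow down the old component.

Along each branch of a joint $p$ we now have a coordinate $z=z_0/t$, where $z_0$ is a uniformizer at $t=1$. Reglue by the Rees algebra of the order filtration on $\widehat{\mathcal O}_{C,p}\subset\prod\mathbb C[[z_0]]$. The associated graded ring is again an $A_j$-singularity.

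Reglue the nodes, and contract the fixed rational components whose only special points are two nodes. The result is a family in $\mathcal A$. Pieces have become points of degree $1$, and joints have become points of degree $-1$. Now (8) gives the weight. ∎

For $j=6,7$ we have $c_j\le3/4$, and some branch is non-dangling because $g\ge4$. For $j\ge8$ we have $c_j<0$. So a point with $j\ge6$ gives a degeneration of positive weight. With (7), this proves that **the semistability conditions of Theorem B are necessary.**

**Lemma 4.2.** *If $C_0$ has at worst $A_5$-singularities, the weight of a degeneration is a sum of weights of chains of $C$, with repetitions allowed. The sum is nonempty if $\mathbb G_m$ acts nontrivially on $C_0$.*

*Proof.* The versal deformation parameters of a non-nodal point have degrees of the same sign as $a_p$. So points with $a_p<0$ persist in the family. Likewise, a node can be smoothed only if its branch degrees have positive sum.

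Link two rosaries whenever they meet at a smoothed node with branches of opposite signs. The rosary with the positive branch is then the faster one. For each integer $s\ge1$, group the rosaries of speed at least $s$ into linked *blocks*. Along a block, the non-nodal singular points alternate in sign.

By (8), $w_u$ is the sum, over all $s$ and all blocks, of the expression (8) for the block with each degree replaced by its sign. The two branches at a link cancel. It remains to find in $C$ a chain with this weight for each block.

The negative points of the block give joints. A negative nodal branch at an end of the block lies at a persistent node, since otherwise the block would continue. Normalize the family along these joints and nodes.

Consider the connected component of the resulting family containing a positive point, of type $j$. Mark the sections created by normalizing. If a branch of the point is dangling, mark also the invariant section through the smooth fixed point of its component. The central fibre is the projective curve $y^2=x^{j+1}$, possibly with an extra rational component between a point at infinity and a marking.

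Contract these extra components and delete the markings. What remains is a graded affine deformation of $y^2=x^{j+1}$, hence has the form $y^2=f(x,t)$, as in [P]. Its fibre at $t=1$ is a piece of type $j$. We have obtained a chain.

Finally, a loose end of a joint is dangling in $C$ exactly when it is dangling in $C_0$. Indeed, after normalizing the joint, a smooth rational connected component deforms to another one. Conversely, it cannot specialize to a reducible tree, because $\omega_{C_0}$ is ample. So the chain has the required weight. ∎

Let $\mathcal F(u)$ be the set of curves in $\mathcal A$ with at worst $A_5$-singularities and no chain of positive weight at $u$. Let $\beta(C)$ be the sum of $\beta_j$ over the non-nodal singular points of $C$.

**Lemma 4.3.** *Suppose $C\in\mathcal F(u)$ has a chain $K$ whose weight vanishes at $u$ and has negative slope. Then there is $C'\in\mathcal F(u)$ with $\beta(C')<\beta(C)$, such that $C\in\mathcal S(u)$ if and only if $C'\in\mathcal S(u)$.*

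*Proof.* Weights of cyclic chains are integer multiples of $c_3-c_5=2-2u$, so $K$ is linear. Its slope is $\sum_{\text{pieces}}\beta_j-\sum_{\text{joints}}\beta_j$, so it has a joint.

Let $C_0$ be given by Lemma 4.1. In its rosary, replace each former joint, together with the components through it, by a compactified smooth piece of the same type. Keep all other singularities. This gives a curve $C'\in\mathcal A$ with $\beta(C')<\beta(C)$. The subcurve $Y'$ replacing the rosary meets the rest of $C'$ only in nodes.

On $Y'$ there is a chain $K'$, obtained from $K$ by interchanging joints and pieces, with $w_u(K')=-w_u(K)=0$. It also degenerates to $C_0$, because a linear rosary is determined by its sequence of singularities (rescale successive components). By (7), $C$ is semistable if and only if $C'$ is.

It remains to show $C'\in\mathcal F(u)$. A piece is either irreducible of positive arithmetic genus, or two smooth rational curves meeting with total multiplicity at least two. The rational components of $Y'$ are smooth and meet any other rational component in at most one node, so they lie in no piece. On each other component of $Y'$, the genus and the attaching points determine the only piece that can occur in a chain.

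Therefore a chain $Q$ of $C'$ is either an interval of $K'$ or has no term on $Y'$.

*Case 1: $Q$ is an interval of $K'$.* Wherever $Q$ stops in the interior of $K'$, it stops at a joint. The at most two complementary intervals thus correspond to chains $K_i$ of $C$ that also stop at joints. Each cut contributes $+1$ both to $w_u(Q)$ and to $w_u(K_i)$, and all other contributions change sign under the interchange. Hence
$$w_u(Q)=w_u(K')+\sum_iw_u(K_i)\le0.$$

*Case 2: $Q$ has no term on $Y'$.* Its terms are then joints and pieces of $C$, disjoint from $K$. A loose end of $Q$ at a node of $C'$ is, in $C$, either at a node or a non-dangling loose end of a joint of $K$.

If the second possibility never occurs, $Q$ is a chain of $C$ with the same weight. Otherwise $Q$ and $K$ concatenate to a linear or cyclic chain of $C$. At each junction a $-1$ and a $+1$ cancel, so its weight is $w_u(Q)+w_u(K)=w_u(Q)$. Either way $w_u(Q)\le0$. ∎

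## 5. Proof of Theorem B

**Lemma 5.1.** *If $u_0\le u$, $C\in\mathcal S(u_0)$ and $C\in\mathcal F(u)$, then $C\in\mathcal S(u)$.*

*Proof.* For $v\in[\frac3{2k+2},\frac3{2k}]$, semistability of $C$ means that $a(v)D_k(\rho)+b(v)D_{k+1}(\rho)\le0$ for all $\rho$, where $a$ and $b$ are affine in $v$. Finitely many $\rho$ suffice, because a Plücker vector has only finitely many possible sets of torus weights.

Suppose $C\notin\mathcal S(u)$. There is then a largest $v\in[u_0,u)$ at which $C$ is semistable, and $v$ is rational. For some $\rho$, the expression above vanishes at $v$ and is positive just beyond $v$.

The limit under $\rho$ is semistable at $v$, since its index is zero. By Theorem 2.1, $\rho$ gives a degeneration with $C_0\in\mathcal S(v)$. In particular $C_0$ has at worst $A_5$-singularities. The weight of this degeneration is minus the Hilbert–Mumford index. It is affine, zero at $v$ and increasing, so it is positive at $u$. By Lemma 4.2, this contradicts $C\in\mathcal F(u)$. ∎

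We prove that $C\in\mathcal F(u)$ implies $C\in\mathcal S(u)$, for all $u$ at once, by induction on $\beta(C)$. The set of $v\in(0,3/4]$ with $C\in\mathcal F(v)$ is cut out by finitely many affine inequalities. Let $u_0$ be its infimum.

If $u_0>0$, some chain has weight zero at $u_0$ and negative slope. Lemma 4.3 and induction give $C\in\mathcal S(u_0)$. Now apply Lemma 5.1.

If $u_0=0$, then $C\in\mathcal F(v)$ for all small $v>0$. This excludes:

- $A_4$- and $A_5$-points, which have weights $1-4v$ and at least $1-3v$;
- connected genus one subcurves meeting the rest in one point, since a minimal one is a piece of type 2 and gives a chain of weight $1+v$ or $1$;
- elliptic chains, since a minimal one consists of pieces and joints of type 3 and has weight $v$.

By (Q4), $C\in\mathcal S(\frac3{2k})$ for $k\gg0$. Lemma 5.1 applies again. Hence $\mathcal S(u)=\mathcal F(u)$.

Finally, let $C$ be semistable. A chain of weight zero gives a semistable point with infinite stabilizer in its orbit closure, so $C$ is not stable. Conversely, if $C$ is not stable, some nontrivial one-parameter subgroup has index zero. It gives a degeneration of weight zero with nontrivial action on $C_0\in\mathcal S(u)$. By Lemma 4.2, some chain has weight zero. ∎

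## 6. Proof of Theorem C

For fixed $g$ there are finitely many chain weight functions. So $\mathcal S(u\pm\epsilon)\subset\mathcal S(u)$. The induced morphisms of projective moduli spaces are birational, because smooth curves are stable.

If the stack changes at $u$, some curve in $\mathcal S(u)$ has a chain of weight zero and nonzero slope. This chain is linear. Consider the corresponding rosary in $C_0\in\mathcal S(u)$. Each of its non-nodal singular points is a joint of $C_0$, and also lies in a piece formed by the components through it.

Suppose the rosary ends in an $A_2$, an $A_4$, or an $A_5$ with a dangling branch. Let $j$ be the type of that terminal piece. If the piece is attached at a node, it is a chain of weight $c_j-1$. If it is attached at a joint of type $j'\in\{3,5\}$, the two form a chain of weight $c_j-c_{j'}+1$, unless the other branch of that joint is dangling.

In the exceptional case $g=4$, $j'=5$ and $j\in\{4,5\}$. The rosary then has weight function $0$ or $\pm u$, which gives no wall. Otherwise, these weights exclude $j=2$ for all $u$, and exclude $j=4,5$ for $u>1/2$. A tacnode has no dangling branch, by ampleness.

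So each end of the rosary is a node, an $A_4$, or an $A_5$ with a dangling branch. Assign these the costs $1$, $4u$ and $3u$. Up to sign, the weight is the alternating sum of the two end costs and the intermediate $c_j$.

*Suppose $u<2/3$.* An $A_5$-point with no dangling branch has weight $2-3u>0$, so all intermediate points are tacnodes. If their number is even, the end costs must be equal, giving $u=1/4$ or $1/3$. If it is odd, the end costs must add up to $2+u$, giving $u\in\{2/7,1/3,2/5,1/2\}$. The values $2/7$ and $2/5$ come only from the costs $(4u,4u)$ and $(3u,3u)$. Then the rosary is all of $C_0$, and $g$ is four plus an odd number.

*Suppose $u\ge2/3$.* Both ends are nodes. The alternating sum is $i(2-2u)$ or $i(2-2u)-u$ for an integer $i$. The only isolated zero of such a function in $[2/3,3/4]$ is $2/3$.

Conversely, let $g\ge6$ and take a general curve of each type in the table. The starred types exist for odd $g$, with $(g-5)/2$ elliptic components. Their chains have the following weights:

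| Wall | Chain weights |
|---|---|
| $1/4$ | $4u-1$ |
| $2/7$ | $7u-2,\ 3u-1,\ -u$ |
| $1/3$ | $3u-1$ |
| $2/5$ | $5u-2,\ 2u-1,\ -u$ |
| $1/2$ | $2u-1,\ -u$ |
| $2/3$ | $3u-2$ |

By Theorem B, each curve is stable for $u$ below its wall and unstable above it. At $u=1/3$, the degeneration of a general point of $\Delta_2$ does not depend on the moduli of the genus 2 tail. So $\Delta_2$ is contracted. ∎
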